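\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\F{{\mathcal F}}
\newcommand\Hyp{\mathrm{Hyp}}
\newcommand\mass{{\mathfrak m}}
\newcommand\p{\partial}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Poincar\'e mass and the Gauss--Bonnet formula]{Poincar\'e mass and the Gauss--Bonnet formula\\ for singular holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A harmonic current of a holomorphic foliation by curves, multiplied by the Poincar\'e metric of the leaves, gives the measure on which the ergodic theory of the foliation is built. Finiteness of this measure was known for isolated singularities, and was an open problem for singular sets of positive dimension.

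We prove that the measure is finite, with a sharp bound, for every foliation by curves on a compact complex manifold. No assumption is made on the singular set, and the manifold need not be K\"ahler. We also compute the total mass. For a current carried by hyperbolic leaves it equals, up to the factor $2\pi$, the degree of the canonical bundle of the foliation minus a Lelong number. This correction is local and is determined by the complex time that trajectories need to escape from the singular set.

As an application, we show that every extremal harmonic current carried by hyperbolic leaves is the limit of the Nevanlinna currents of almost any of its leaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background on the Poincar\'e mass}

Consider a compact connected complex manifold $M$ with a Hermitian form $\omega$, a holomorphic line bundle $K$ over $M$, and a nonzero holomorphic section $v$ of $TM\otimes K$. These data define a foliation by curves $\F$ with canonical bundle $K$ and singular set $E=\{v=0\}$. Its leaves are Riemann surfaces immersed in $M^\circ=M\setminus E$. (The foliation is called saturated if $\operatorname{codim}E\geq2$; we will not need this condition.) Let $\Hyp\subset M^\circ$ be the union of the hyperbolic leaves. On such a leaf we denote by $\omega_P$ the area form of the complete conformal metric of curvature $-1$, and on the other leaves we set $\omega_P=0$.

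By a \emph{harmonic current} we mean a positive current $T$ of bidimension $(1,1)$ on $M^\circ$ which is directed by $\F$ and satisfies
\[
dd^cT=0,\qquad \|T\|:=\int T\wedge\omega<\infty .
\]
Here $dd^c=\frac i\pi\p\bar\p$, integrals are taken over $M^\circ$, and ``directed'' means that $T\wedge\gamma=0$ for every local holomorphic 1-form $\gamma$ vanishing on the leaves. Any positive directed $dd^c$-closed current on $M$ restricts to such a $T$. These currents are the counterpart of Garnett's harmonic measures \cite{Ga}; see \cite{BS,FS} for their existence and basic properties. The \emph{Poincar\'e mass} of $T$ is
\[
\mass(T)=\int T\wedge\omega_P\in[0,\infty].
\]

If $E$ is empty and all leaves are hyperbolic, then $\omega_P$ is continuous, and the Gauss--Bonnet theorem for laminations gives $\mass(T)=2\pi\,T\cdot K$, see \cite{Gh,Ca}. Here $T\cdot K=\int T\wedge\Theta$ for a Chern form $\Theta$ of $K$.

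In the presence of singularities $\omega_P$ can blow up along $E$, and already the finiteness of $\mass(T)$ is in question. It matters because ergodic theorems for the leaves require a finite measure. Dinh, Nguy\^en and Sibony \cite{DNS} proved finiteness for isolated linearizable singularities and deduced the equidistribution of leaves. Estimates of $\omega_P$ near nondegenerate singular points were obtained by Bacher \cite{Ba}. Nguy\^en \cite{Ng} established the formula $\mass(T)=2\pi\,T\cdot K$ for Brody hyperbolic foliations with hyperbolic singularities on projective surfaces.

Recently Chen \cite{Ch}, answering a question from the list of Dinh and Sibony \cite{DS}, treated finite singular sets on compact K\"ahler manifolds. He asked \cite[Open problem 5.1]{Ch} whether an estimate
\begin{equation}\label{eq:problem}
\mass(T)\leq C(M,\omega,\F)\,\|T\|
\end{equation}
holds on such manifolds when $E$ is allowed to have positive dimension. In this paper we prove \eqref{eq:problem} and compute its left hand side.

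\subsection{A setup for arbitrary singularities}

There are no normal forms along a general singular set, and we will not try to describe $\omega_P$ there. Instead we view $\omega_P$ as a metric on the line bundle $K^{-1}$, which is defined across $E$, and compare it with the complex time of the local flows.

A trivialization of $K$ over a coordinate ball $U$ turns $v$ into a vector field. For $x\in U\setminus E$ let $R(x)$ be the radius of the largest disc $\{|t|<R\}\subset\C$ on which the trajectory of $x$ is defined and stays in $U$. We call $R$ the \emph{escape time}. The local functions $-\log R$ agree up to bounded terms, and in Section \ref{sect:escape} we glue them to a function $\varphi$ on $M^\circ$, the \emph{escape potential} of $\F$. It is bounded above and satisfies $dd^c\varphi\geq-C\omega$ along the leaves. To any function with these two properties we attach the Lelong number
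\[
\nu(T,\varphi)=-\int T\wedge dd^c\varphi .
\]
It is finite and nonnegative, and it depends only on the germs of $T$ and $\varphi$ along $E$. This is an analogue, for harmonic currents, of Demailly's generalized Lelong numbers \cite[Ch.\,III]{De}.

\subsection{Overview of the results}

The restriction $T_h$ of a harmonic current $T$ to $\Hyp$ is again harmonic, and $\mass(T)=\mass(T_h)$. We say that $T$ is carried by hyperbolic leaves if $T=T_h$. Our first result solves the problem \eqref{eq:problem}, also for non-K\"ahler manifolds.

\begin{theorem}\label{Th1}
Let $\F$ be a foliation by curves on a compact complex manifold, with an arbitrary singular set. Let $C_0\geq0$ be such that $\Theta\leq C_0\,\omega$ for some Chern form $\Theta$ of $K$. Then every harmonic current satisfies
\[
\mass(T)\leq2\pi\,T_h\cdot K\leq2\pi C_0\|T\| .
\]
\end{theorem}

For a foliation of degree $d\geq2$ on $\C P^k$ this reads $\mass(T)\leq2\pi(d-1)\|T\|$, and the constant is sharp (Section \ref{sect:ExB}). The defect in the first inequality can be computed exactly.

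\begin{theorem}\label{Th2}
If $T$ is a harmonic current carried by hyperbolic leaves and $\varphi$ is the escape potential of $\F$, then
\[
\mass(T)=2\pi\bigl(T\cdot K-\nu(T,\varphi)\bigr).
\]
\end{theorem}

The right hand side does not involve the uniformization of leaves, and the correction term can be estimated from the local equations of $\F$. Let us call $E$ \emph{nondegenerate} if it is a disjoint union of submanifolds and the linear part of $v$ acts invertibly on their normal bundles. For an isolated point $a\in E$, with local coordinates $z$ centered at $a$, let $m_a$ be the vanishing order of $v$ and let $\ell_a\geq m_a$ be its {\L}ojasiewicz exponent, i.e., the least $\ell$ such that $\|v\|\geq c\|z\|^\ell$ near $a$ for some $c>0$. We denote by $\nu(T,a)$ the classical Lelong number.

\begin{cor}\label{Cor1}
Let $T$ be a harmonic current carried by hyperbolic leaves.\\
{\rm (i)} If $E$ is nondegenerate, then $\mass(T)=2\pi\,T\cdot K$.\\
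{\rm (ii)} If $E$ is finite, then
\[
\sum_{a\in E}(m_a-1)\,\nu(T,a)\ \leq\ T\cdot K-\frac{\mass(T)}{2\pi}\ \leq\ \sum_{a\in E}(\ell_a-1)\,\nu(T,a).
\]
\end{cor}

Thus the classical formula holds for any isolated singularities at which $T$ has zero Lelong numbers.

For $x\in\Hyp$ let $\phi_x$ be a universal covering map from the unit disc $\D$ to the leaf of $x$, with $\phi_x(0)=x$. A nonzero harmonic current is \emph{extremal} if it spans an extremal ray in the cone of harmonic currents. The next result extends the geometric ergodic theorem of \cite{DNS} to all singular sets, and gives the normalizing constant.

\begin{theorem}\label{Th3}
Let $T$ be an extremal harmonic current carried by hyperbolic leaves. Then for almost every $x$ with respect to $T\wedge\omega_P$ we have, in the sense of currents on $M$,
\[
\lim_{r\to1}\ \frac1{\log\frac1{1-r}}\ (\phi_x)_*\Bigl(\log^+\frac r{|\zeta|}\Bigr)=\frac{T}{T\cdot K-\nu(T,\varphi)} .
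\]
\end{theorem}

Let us indicate the origin of the tools. The upper bound for $\mass(T)$ uses a truncation that is standard in pluripotential theory. Treating $\omega_P$ as a metric on the tangent bundle of the foliation is the viewpoint of Brunella \cite{Br}, although we do not need his theorem on plurisubharmonic variation. The lower bound is a version, for harmonic currents, of McQuillan's tautological inequality \cite{Mc}. The two bounds meet because of an integrability property of the escape time (Proposition \ref{prop:escape}). In the proof of Theorem \ref{Th3} we follow \cite{DNS} in comparing Nevanlinna averages with heat diffusion.

Theorem \ref{Th1} is proved in Section \ref{sect:weights} as Proposition \ref{prop:finite}. Theorems \ref{Th2} and \ref{Th3} are obtained in Section \ref{sect:averages} from Propositions \ref{prop:GB} and \ref{prop:ergodic}, respectively, and Corollary \ref{Cor1} from Proposition \ref{prop:bounds}. That section closes with three examples. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

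\section{Weights and their Lelong numbers}\label{sect:weights}

In this section $T$ is a harmonic current. We develop integration by parts against $T$ for functions that are only Borel in the transversal direction, and apply it to the escape time and to the Poincar\'e metric.

\subsection{Leafwise measures and the Stokes formula}

Let us recall the local structure of harmonic currents, see \cite{BS} and \cite[\S2]{DNS}. In a flow box $\D\times\Sigma\Subset M^\circ$ with plaques $V_a=\D\times\{a\}$ one has
\begin{equation}\label{eq:local}
T=\int_\Sigma h_a[V_a]\,d\lambda(a),
\end{equation}
where $\lambda$ is a positive measure and $h_a$ is a Borel family of positive harmonic functions on $\D$ with $\int h_a(0)\,d\lambda(a)<\infty$. The product $h_a\,d\lambda(a)$ is uniquely determined by $T$, and every current of this form is $dd^c$-closed. In particular, the restriction of $T$ to a Borel union of leaves is harmonic. If such a union carries $T$, then the functions considered below need only be defined on it.

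A \emph{leafwise measure} $\alpha$ is a family of positive Radon measures, one on each leaf, such that $a\mapsto\alpha|_{V_a}$ is Borel in every flow box. The formula
\[
T\wedge\alpha=\int_\Sigma h_a\,\alpha|_{V_a}\,d\lambda(a)
\]
defines a positive measure on $M^\circ$, which is independent of the flow box by the uniqueness in \eqref{eq:local}. For a continuous positive $(1,1)$-form this is the usual product. From now on $dd^cf$ is computed along the leaves, in the sense of distributions, and forms are restricted to the leaves.

\begin{lemma}\label{lem:stokes}
Let $f$ be a bounded Borel function vanishing outside a compact subset of $M^\circ$. Suppose that $dd^cf=\alpha-\beta$ for leafwise measures $\alpha,\beta$, where $T\wedge\beta$ is finite. Then $\int T\wedge\alpha=\int T\wedge\beta$.
\end{lemma}

\begin{proof}
Take a locally finite smooth partition of unity $\{\chi_i\}$ on $M^\circ$ with compact supports in flow boxes. On each plaque we have
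\[
\int_{V_a}\chi_ih_a\,\alpha=\int_{V_a}\chi_ih_a\,\beta+\int_{V_a}f\,dd^c(\chi_ih_a).
\]
By Harnack's inequality the density of $dd^c(\chi_ih_a)$ is bounded by $C_ih_a(0)$. Hence $\rho_i=\int dd^c(\chi_ih_a)\,d\lambda(a)$ is a finite signed measure with compact support, and
\[
\int\chi_i\,T\wedge\alpha=\int\chi_i\,T\wedge\beta+\int f\,d\rho_i .
\]
As a distribution, $\rho_i$ equals $dd^c(\chi_iT)$. Therefore the locally finite sum of measures $\sum\rho_i$ is zero, and summation over $i$ gives the claim.
\end{proof}

Fix a smooth Hermitian metric on $K$, with Chern form $\Theta$. Since $v$ is a holomorphic section of a Hermitian vector bundle over a compact manifold, the function $\log\|v\|$ is bounded above, tends to $-\infty$ along $E$, and satisfies $dd^c\log\|v\|\geq-C_1\omega$ on $M^\circ$ for some $C_1>0$. With its help we remove the condition on the support, at the price of an inequality.

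\begin{prop}\label{prop:stokes}
Let $f$ be a real Borel function which is bounded above and continuous on each leaf. Suppose that $dd^cf=\alpha-\beta$ for leafwise measures $\alpha,\beta$, where $T\wedge\beta$ is finite. Then $\int T\wedge\alpha\leq\int T\wedge\beta$.
\end{prop}

\begin{proof}
For $\epsilon>0$ put $F=f+\epsilon\log\|v\|$ and $\beta'=\beta+\epsilon C_1\omega$, so that $dd^cF+\beta'\geq\alpha$. The function $F_n=\max(F+n,0)$ is bounded and vanishes near $E$. If $b$ is a local subharmonic potential of $\beta'$ on a leaf, then $F_n+b=\max(F+n+b,b)$ is subharmonic. Thus $\alpha_n=dd^cF_n+\beta'$ is a leafwise measure, and $\alpha_n\geq\alpha$ on the leafwise open set $\{F>-n\}$. Lemma \ref{lem:stokes} gives
\[
\int_{\{F>-n\}}T\wedge\alpha\leq\int T\wedge\alpha_n=\int T\wedge\beta+\epsilon C_1\|T\| .
\]
Now let $n\to\infty$, and then $\epsilon\to0$.
\end{proof}

\subsection{Lelong numbers}

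\begin{definition}
A \emph{weight} is a real Borel function $\psi$ which is bounded above, is continuous on each leaf, and satisfies $dd^c\psi\geq-C\omega$ for some constant $C$. The \emph{Lelong number} of $T$ with respect to $\psi$ is $\nu(T,\psi)=-\int T\wedge dd^c\psi$.
\end{definition}

Proposition \ref{prop:stokes} with $\beta=C\omega$ shows that $T\wedge dd^c\psi$ is a finite signed measure and that $\nu(T,\psi)\geq0$. The Lelong number is additive and positively homogeneous in $\psi$. Applying the same proposition to a difference of two weights we get the following.

\begin{cor}\label{cor:compare}
If weights satisfy $\psi_1\leq\psi_2+C$, then $\nu(T,\psi_1)\geq\nu(T,\psi_2)$. In particular, $\nu(T,\psi)=0$ for every bounded weight $\psi$.
\end{cor}

Smooth real functions on $M$ are bounded weights. Hence the extension of $T$ by zero is $dd^c$-closed on $M$, as also follows from \cite{DEE}, and $T\cdot K$ does not depend on the choice of $\Theta$. Furthermore, for any weight
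\begin{equation}\label{eq:locality}
\nu(T,\psi)=\int T\wedge dd^c\bigl(\max(\psi,-n)-\psi\bigr),
\end{equation}
and the integrand is carried by $\{\psi\leq-n\}$. If $\psi$ is locally bounded on $M^\circ$, this shows that $\nu(T,\psi)$ depends only on the germs of $T$ and $\psi$ along $E$.

\begin{remark}\label{rk:classical}
Let $a$ be an isolated point of $E$, and let $\psi_a$ be a smooth function on $M\setminus\{a\}$ equal to $\log\|z\|$ near $a$. Replacing $\psi_a$ on a small ball $B_r=\{\|z\|<r\}$ by $\log r+\frac12(\|z\|^2/r^2-1)$ we get a bounded weight of class $C^{1,1}$. Consequently
\[
\nu(T,\psi_a)=\frac1{2r^2}\int_{B_r}T\wedge dd^c\|z\|^2-\int_{B_r\setminus\{a\}}T\wedge dd^c\log\|z\| .
\]
The last integral tends to $0$ with $r$. So $\nu(T,\psi_a)$ is the limit of the first term, which is the Lelong number $\nu(T,a)$ as defined by Skoda \cite{Sk}.
\end{remark}

\subsection{The escape potential}\label{sect:escape}

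Choose finitely many coordinate balls $U_j=\{\|z_j\|<3\}$ such that the smaller balls $\{\|z_j\|<1\}$ cover $M$. We require that the coordinates $z_j$ and a holomorphic frame $e_j$ of $K^{-1}$ are defined near $\overline{U_j}$, and we denote by $v_j$ the vector field $v(e_j)$. The time $t$ of $v_j$ is a local coordinate on the leaves. If $dA_t$ is its Euclidean area form, then
\[
\omega_0=\|e_j\|^2\,dA_t
\]
is a leafwise area form independent of $j$, and $\omega=\|v\|^2\omega_0$ on the leaves.

For $x\in U_j\setminus E$ let $R_j(x)$ be the largest $R$ for which there is a trajectory
\[
\gamma\colon\{|t|<R\}\to U_j,\qquad\gamma'=v_j(\gamma),\quad\gamma(0)=x .
\]
The points of $E$ are stationary, so $\gamma$ avoids $E$ and takes values in the leaf of $x$. The function $R_j$ is lower semicontinuous, and $R_j\geq c$ on $\{\|z_j\|\leq2\}$ by the existence theorem for ODEs. By the Schwarz lemma
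\begin{equation}\label{eq:schwarz}
\|z_j(\gamma(t))-z_j(x)\|\leq\frac{6|t|}{R_j(x)},\qquad R_j(x)\leq\frac C{\|v(x)\|} .
\end{equation}

\begin{lemma}\label{lem:R}
{\rm (i)} We have $R_j\geq cR_i$ on $\{\|z_i\|\leq2\}\cap\{\|z_j\|\leq2\}\cap M^\circ$.\\
{\rm (ii)} For every $x\in U_j\setminus E$ there is $t_1\in\C$ with $|t_1|=R_j(x)$ such that for small $t$
\[
R_j(x)-|t|\leq R_j(\gamma(t))\leq|t-t_1| .
\]
\end{lemma}

\begin{proof}
(i) Write $v_i=g\,v_j$, and let $\gamma$ be the trajectory of $v_i$ through $x$. By \eqref{eq:schwarz} there is $\delta>0$, independent of $x$, such that for $|t|<\delta R_i(x)$ the point $\gamma(t)$ lies in $U_j$ and $|g(\gamma(t))/g(x)-1|\leq\frac12$. Then $\tau(t)=\int_0^tg(\gamma(s))\,ds$ is injective on this disc, and by Rouch\'e's theorem its image contains the disc of radius $\frac12|g(x)|\,\delta R_i(x)$ about $0$. The map $\gamma\circ\tau^{-1}$ is a trajectory of $v_j$ in $U_j$, and $|g(x)|\geq c$.

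(ii) The first inequality is clear. By maximality of $R_j(x)$ there is a point $t_1$ on the boundary circle near which $\gamma$ does not extend as a trajectory in $U_j$. If $R_j(\gamma(t))>|t-t_1|$, then the trajectory through $\gamma(t)$ would give such an extension, since two discs have connected intersection.
\end{proof}

Part (ii) is the classical argument for subharmonicity of minus the logarithm of the boundary distance. Now put $\varphi_j=-\log R_j-A\|z_j\|^2$, where $A$ is a large constant.

\begin{definition}
The \emph{escape potential} of $\F$ is the function on $M^\circ$ given by
\[
\varphi(x)=\max\{\varphi_j(x)\mid x\in U_j,\ \|z_j(x)\|\leq2\}.
\]
\end{definition}

By Lemma \ref{lem:R}(i), for large $A$ an index with $\|z_j(x)\|^2\geq3$ never realizes the maximum, because it loses to any index with $\|z_i(x)\|<1$. Thus near each point $\varphi$ is the maximum of a fixed collection of the functions $\varphi_j$. The same lemma gives $\varphi=-\log R_j+O(1)$ on $\{\|z_j\|\leq2\}$, and shows that other choices of charts and frames change $\varphi$ by a bounded function. The bounds on $R_j$ become
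\begin{equation}\label{eq:phibounds}
\log\|v\|-C\leq\varphi\leq C .
\end{equation}

\begin{prop}\label{prop:escape}
The escape potential is a weight, and for every $\epsilon>0$
\[
\int e^{(2+\epsilon)\varphi}\,T\wedge\omega_0<\infty .
\]
\end{prop}

\begin{proof}
The function $\varphi$ is Borel, and it is continuous on leaves by Lemma \ref{lem:R}(ii). Fix $x$ and an index $j$ with $\varphi(x)=\varphi_j(x)$. On the leaf near $x$ the smooth function
\[
\tilde\varphi(t)=-\log|t-t_1|-A\|z_j(\gamma(t))\|^2
\]
satisfies $\tilde\varphi\leq\varphi$, with equality at $t=0$. At this point its Euclidean Laplacian and gradient obey
\[
\Delta\tilde\varphi\geq-C\|v\|^2,\qquad|\nabla\tilde\varphi|^2\geq\frac1{2R_j^2}-C\|v\|^2\geq c\,e^{2\varphi}-C\|v\|^2,
\]
with constants independent of $x$. Since $\Delta e^{\epsilon\tilde\varphi}=e^{\epsilon\tilde\varphi}(\epsilon^2|\nabla\tilde\varphi|^2+\epsilon\Delta\tilde\varphi)$ and $\varphi$ is bounded above, we obtain
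\begin{equation}\label{eq:barrier}
dd^c\varphi\geq-C\omega,\qquad dd^ce^{\epsilon\varphi}\geq c_\epsilon\,e^{(2+\epsilon)\varphi}\omega_0-C_\epsilon\,\omega
\end{equation}
in the following sense: at every point the function is touched from below by a smooth function satisfying the inequality at that point.

Such inequalities also hold in the sense of distributions. Indeed, suppose $\Delta f\geq g$ in the above sense, with $f,g$ continuous, and $g>\kappa$ on a disc. Then $f-\kappa|t|^2/4$ has the local sub-mean value property on this disc, so it is subharmonic. Covering by small discs gives $\Delta f\geq g$.

The first inequality in \eqref{eq:barrier} says that $\varphi$ is a weight. The second, together with Proposition \ref{prop:stokes} for $f=e^{\epsilon\varphi}$ and $\beta=C_\epsilon\omega$, bounds the integral by $C_\epsilon\|T\|/c_\epsilon$.
\end{proof}

By Corollary \ref{cor:compare} the number $\nu(T,\varphi)$ is independent of all choices, and by \eqref{eq:locality} and \eqref{eq:phibounds} it is local along $E$. It can be estimated as follows.

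\begin{prop}\label{prop:bounds}
{\rm (i)} If $E$ is nondegenerate, then $\nu(T,\varphi)=0$.\\
{\rm (ii)} If $E$ is finite, then $\sum_a(m_a-1)\,\nu(T,a)\leq\nu(T,\varphi)\leq\sum_a(\ell_a-1)\,\nu(T,a)$.
\end{prop}

\begin{proof}
Let $a\in E$ with $\|z_j(a)\|<1$. Suppose that on a neighborhood $W$ of $a$ there is a holomorphic map $y\colon W\to\C^q$, vanishing exactly on $E$, such that $\|y\|\leq1$ and $\|v_j(y)\|\geq c\|y\|^\ell$ for some $\ell\geq1$. We claim that near $a$
\begin{equation}\label{eq:loj}
R_j\leq C\,\|y\|^{1-\ell}\bigl(1+\bigl|\log\|y\|\bigr|\bigr).
\end{equation}
By \eqref{eq:schwarz} there is $\delta\in(0,1)$ such that for $x$ close to $a$ the trajectory stays in $W$ for $|t|\leq\rho:=\delta R_j(x)$. Let $N$ be the least integer exceeding $|\log\|y(x)\||$, and let $Y_i$ be the maximum of $\|y\circ\gamma\|$ on $\{|t|\leq i\rho/N\}$. Since $Y_0=\|y(x)\|$ and $Y_N\leq1$, there is $i<N$ with $Y_{i+1}\leq eY_i$. Cauchy's estimate at a point where the maximum $Y_i$ is attained gives
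\[
c\,Y_i^\ell\leq\|(y\circ\gamma)'\|\leq eY_iN/\rho .
\]
As $Y_i\geq\|y(x)\|$, this proves \eqref{eq:loj}. Hence $\varphi\geq(\ell-1+\epsilon)\log\|y\|-C_\epsilon$ near $a$, for every $\epsilon>0$.

(i) Take for $y$ normal coordinates to $E$. Then $\ell=1$ and $\|v\|\leq C\|y\|$. Together with \eqref{eq:phibounds} this gives $\varphi\geq\epsilon\log\|v\|-C_\epsilon$ on $M^\circ$. By Corollary \ref{cor:compare} we get $0\leq\nu(T,\varphi)\leq\epsilon\,\nu(T,\log\|v\|)$ for all $\epsilon>0$.

(ii) Take $y=z$ and $\ell=\ell_a$. In the other direction, the bound $\|v\|\leq C\|z\|^{m_a}$ implies that the trajectory of $x$ stays in the ball of radius $2\|z(x)\|$ about $a$ for $|t|\leq c\|z(x)\|^{1-m_a}$. With the weights $\psi_a$ of Remark \ref{rk:classical} we thus have
\[
\sum_a(\ell_a-1+\epsilon)\psi_a-C_\epsilon\leq\varphi\leq\sum_a(m_a-1)\psi_a+C,
\]
and it remains to apply Corollary \ref{cor:compare}.
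\end{proof}

\subsection{The Poincar\'e metric as a weight}\label{sect:finite}

For $x\in M^\circ$ let $\eta(x)\in(0,\infty]$ be the supremum of $\|f'(0)\|$ over holomorphic maps $f$ from $\D$ to the leaf of $x$ with $f(0)=x$. This function is lower semicontinuous, because a relatively compact part of such a disc can be moved to nearby leaves, see \cite{Ca,FS}. We have $\Hyp=\{\eta<\infty\}$ and $\omega_P=4\eta^{-2}\omega$. Therefore $\Hyp$ is Borel and $\omega_P$ is a leafwise measure. Define the function $u$ on $\Hyp$ by
\[
\omega_P=e^{2u}\omega_0 .
\]

\begin{prop}\label{prop:finite}
The function $u$ is a weight on $\Hyp$, and $u\leq\varphi+C$. If $T$ is carried by hyperbolic leaves, then $\mass(T)$ is finite and
\begin{equation}\label{eq:nu_u}
\frac{\mass(T)}{2\pi}=T\cdot K-\nu(T,u)\leq T\cdot K-\nu(T,\varphi)\leq T\cdot K .
\end{equation}
\end{prop}

\begin{proof}
In the time coordinate of $v_j$ we have $\omega_P=\varrho^2dA_t$ with $\varrho=e^u\|e_j\|$. The trajectory through $x$ maps the disc of radius $R_j(x)$ to the leaf, so the Schwarz--Pick lemma gives $\varrho(x)\leq2/R_j(x)$. Hence $u\leq\varphi+C$, and $u$ is bounded above.

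The condition that the curvature equals $-1$ means $dd^c\log\varrho=\omega_P/2\pi$. As $e_j$ is a holomorphic frame of $K^{-1}$, we have $dd^c\log\|e_j\|=\Theta$. It follows that
\[
dd^cu=\frac{\omega_P}{2\pi}-\Theta\geq-C\omega .
\]
Thus $u$ is a weight, and the measure $T\wedge dd^cu$ is finite. Integrating the last identity against $T$ gives the equality in \eqref{eq:nu_u}. The inequalities follow from Corollary \ref{cor:compare}.
\end{proof}

Applied to $T_h$, this proposition proves Theorem \ref{Th1}.

\section{Averages on hyperbolic leaves}\label{sect:averages}

In this section $T$ is a harmonic current carried by hyperbolic leaves, and $\mu=T\wedge\omega_P$. By Proposition \ref{prop:finite} this is a finite measure on $\Hyp$. To prove Theorem \ref{Th2} we need the inequality $\nu(T,u)\leq\nu(T,\varphi)$. No pointwise lower bound for $u$ is available, since a leaf can be very close to a parabolic one. We will instead compare $u$ and $\varphi$ in the mean.

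\subsection{Circular means}

The coverings $\phi_x$ can be chosen so that $(x,\zeta)\mapsto\phi_x(\zeta)$ is Borel. Indeed, fix a Borel unit vector field $\xi$ tangent to $\F$. In the Polish space of holomorphic maps $f\colon\D\to M^\circ$ tangent to $\F$, the condition $f'(0)=(\eta\xi)(f(0))$ defines a Borel subset. By the Schwarz lemma it consists of universal coverings, and $f\mapsto f(0)$ maps it bijectively onto $\Hyp$. The inverse map is Borel by the Lusin--Souslin theorem.

For $0<r<1$ let $\sigma_{x,r}$ be the image under $\phi_x$ of the uniform probability measure on $\{|\zeta|=r\}$. For a function $f$ and a leafwise measure $\alpha$ define
\[
A_rf(x)=\int f\,d\sigma_{x,r},\qquad A_r\alpha=\int\sigma_{y,r}\,d\alpha(y),\qquad G_r\alpha(x)=\int_\D\log^+\frac r{|\zeta|}\ \phi_x^*\alpha,
\]
where the second formula is understood on each leaf separately. Jensen's formula reads $A_rf-f=G_r(dd^cf)$. Applied on $\D$ to the function $-\log(1-|\zeta|^2)$, it gives
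\[
G_r\omega_P=2\pi\,m(r),\qquad m(r):=\log\frac1{1-r^2}.
\]
Let $a(s)$ denote the Poincar\'e area of $\{|\zeta|<s\}$. We will use the identities
\begin{equation}\label{eq:kernel}
\begin{gathered}
dd^cG_r\alpha=A_r\alpha-\alpha,\qquad A_r(f\omega_P)=(A_rf)\,\omega_P,\\
(G_r\alpha)\,\omega_P=\int_0^r\log\frac rs\ A_s\alpha\ da(s).
\end{gathered}
\end{equation}
To verify them, lift to $\D$. There $A_r$ is symmetric with respect to $\omega_P$, and the kernel $k(x,y)$ of $G_r$ depends only on the hyperbolic distance, so it is symmetric too. In coordinates centered at $y$ it equals $\log^+(r/|\zeta|)$, whence $dd^ck(\cdot,y)=\sigma_{y,r}-\delta_y$ and $k(\cdot,y)\,\omega_P=\int_0^r\log(r/s)\,\sigma_{y,s}\,da(s)$.

\begin{lemma}\label{lem:transport}
Let $\alpha$ be a leafwise measure on $\Hyp$ such that $T\wedge\alpha$ is finite and $G_r\alpha$ is finite and continuous on each leaf. Then for $0<s\leq r$
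\[
\int T\wedge A_s\alpha=\int T\wedge\alpha,\qquad\int G_r\alpha\,d\mu=2\pi\,m(r)\int T\wedge\alpha .
\]
\end{lemma}

\begin{proof}
Let $B_n$ be the set of $y\in\Hyp$ such that $G_r\alpha\leq n$ and $\|v\|\geq1/n$ on $\phi_y(\{|\zeta|\leq r\})$. These sets increase to $\Hyp$. They are Borel, as it suffices to test a countable dense set of $\zeta$. Let $\alpha_n$ be the restriction of $\alpha$ to $B_n$.

If $G_s\alpha_n(x)\neq0$, then $x\in\phi_y(\{|\zeta|\leq r\})$ for some $y\in B_n$, and so $G_s\alpha_n(x)\leq G_r\alpha(x)\leq n$ and $\|v(x)\|\geq1/n$. Thus Lemma \ref{lem:stokes} applies to $f=G_s\alpha_n$, and by \eqref{eq:kernel} it gives $\int T\wedge A_s\alpha_n=\int T\wedge\alpha_n$. The first claim follows by monotone convergence. The second follows from the first and the last identity in \eqref{eq:kernel}, since $\int_0^r\log(r/s)\,da(s)=2\pi m(r)$.
\end{proof}

\begin{prop}\label{prop:invariance}
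{\rm (i)} For every Borel function $f\geq0$ we have $\int A_rf\,d\mu=\int f\,d\mu$.\\
{\rm (ii)} For every weight $\psi$ the function $A_r\psi-\psi$ is $\mu$-integrable, and
\[
\int(A_r\psi-\psi)\,d\mu=-2\pi\,m(r)\,\nu(T,\psi).
\]
\end{prop}

\begin{proof}
(i) For bounded $f$ the function $G_r(f\omega_P)$ is continuous on leaves, being the convolution of a bounded function with an integrable kernel. So Lemma \ref{lem:transport} applies to $\alpha=f\omega_P$. The general case follows by monotone convergence.

(ii) Put $\beta=C\omega$ and $\alpha=dd^c\psi+\beta\geq0$. Then $A_r\psi-\psi=G_r\alpha-G_r\beta$. The left hand side and $G_r\beta$ are continuous on leaves, hence so is $G_r\alpha$. Now apply Lemma \ref{lem:transport} to $\alpha$ and $\beta$.
\end{proof}

\subsection{The Gauss--Bonnet formula}

We can now replace the upper bound in Corollary \ref{cor:compare} by an integrability condition.

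\begin{lemma}\label{lem:compare}
If $\psi_1,\psi_2$ are weights and $(\psi_1-\psi_2)^+\in L^1(\mu)$, then $\nu(T,\psi_1)\geq\nu(T,\psi_2)$.
\end{lemma}

\begin{proof}
Let $w=\psi_1-\psi_2$ and $w_n=\max(w,-n)$, and fix $r$. The function $A_rw_n-w_n$ is at least $A_rw-w$ where $w>-n$, and it is nonnegative elsewhere. Since $\mu$ is finite, $w_n$ is integrable, and Proposition \ref{prop:invariance}(i) yields
\[
0=\int(A_rw_n-w_n)\,d\mu\geq\int_{\{w>-n\}}(A_rw-w)\,d\mu .
\]
By Proposition \ref{prop:invariance}(ii) the right hand side tends to $2\pi m(r)\bigl(\nu(T,\psi_2)-\nu(T,\psi_1)\bigr)$ as $n\to\infty$.
\end{proof}

\begin{prop}\label{prop:GB}
The Poincar\'e metric and the escape potential have the same Lelong number: $\nu(T,u)=\nu(T,\varphi)$.
\end{prop}

\begin{proof}
We know from \eqref{eq:nu_u} that $\nu(T,u)\geq\nu(T,\varphi)$. For $\epsilon>0$ put $w=(1+\epsilon)\varphi-u$. Since $\omega_P=e^{2u}\omega_0$, Proposition \ref{prop:escape} gives
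\[
\int w^+d\mu\leq\int e^{2w}d\mu=\int e^{(2+2\epsilon)\varphi}\,T\wedge\omega_0<\infty .
\]
By Lemma \ref{lem:compare} we get $(1+\epsilon)\,\nu(T,\varphi)\geq\nu(T,u)$, and we let $\epsilon\to0$.
\end{proof}

Together with \eqref{eq:nu_u} this proves Theorem \ref{Th2}. Corollary \ref{Cor1} then follows from Proposition \ref{prop:bounds}.

\subsection{Equidistribution of leaves}

Let $\Delta_P$ be the Laplacian of the Poincar\'e metric, so that $dd^cf=\frac1{2\pi}(\Delta_Pf)\,\omega_P$. Let $Z_t$ be the diffusion on $\D$ with generator $\Delta_P$ starting at $0$, and let $\pi_t$ be the law of $|Z_t|$. By rotational symmetry, the leafwise heat semigroup is
\[
P_tf=\int A_rf\,d\pi_t(r).
\]
It preserves $\mu$ by Proposition \ref{prop:invariance}(i). We will use Hopf's ergodic theorem \cite{Kr}: if a Markov operator $P$ preserves a finite measure and $g$ is integrable, then $\frac1n\sum_{j<n}P^jg$ converges almost everywhere and in $L^1$ to a $P$-invariant function.

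\begin{prop}\label{prop:ergodic}
Suppose that $T$ is extremal, and let $f\in L^1(\mu)$ be a Borel function. Then for $\mu$-almost every $x$
\[
\lim_{r\to1}\frac{G_r(f\omega_P)(x)}{2\pi\,m(r)}=I(f):=\frac1{\mass(T)}\int f\,d\mu .
\]
\end{prop}

\begin{proof}
We first show that a real $P_1$-invariant function $g\in L^1(\mu)$ is constant almost everywhere. For $b\in\mathbb R$ we have $P_1(g-b)^+\geq(g-b)^+$, and both sides have the same integral, so $(g-b)^+$ is invariant. Differentiating in $b$ from the right, we see that the indicator of $B=\{g>b\}$ is invariant. Thus $B$ coincides almost everywhere with $B'=\{P_1\mathbf 1_B>0\}$. As the heat kernel is positive, $B'$ is the union of the leaves that meet $B$ in a set of positive area. The restrictions of $T$ to $B'$ and to its complement are harmonic, so one of them vanishes by extremality. This proves the claim.

We may assume $f\geq0$. Apply Hopf's theorem to $P_1$ and $g=\int_0^1P_sf\,ds$. Since the function $S(t)=\int_0^tP_sf(x)\,ds$ is nondecreasing, we obtain $S(t)/t\to I(f)$ for almost every $x$. Next, we have
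\begin{equation}\label{eq:heat}
S(t)=\frac1{2\pi}\int G_r(f\omega_P)(x)\,d\pi_t(r).
\end{equation}
Indeed, both sides are integrals of $f\circ\phi_x$ against positive measures on $\D$, so it suffices to compare them on a smooth function with compact support in $\D$. Such a function equals $\Delta_PF$ for a bounded Green potential $F$. By the formulas of Dynkin and Jensen, both sides are then equal to $\mathbb E\,F(Z_t)-F(0)$.

The function $m(|\zeta|)$ has Laplacian $1$ and gradient of length at most $1$ in the Poincar\'e metric. Hence $m(|Z_t|)-t$ is a martingale with variance at most $2t$. Fix $\epsilon>0$ and put $t=(1+\epsilon)m(r)$. By Chebyshev's inequality $\pi_t([r,1))\to1$ as $r\to1$. Since $G_r(f\omega_P)$ is nondecreasing in $r$, formula \eqref{eq:heat} gives
\[
\frac1{2\pi}\,G_r(f\omega_P)(x)\ \pi_t([r,1))\leq S(t).
\]
As $\epsilon$ is arbitrary, the upper limit of the quotient in the statement is at most $I(f)$ almost everywhere. Applying this to $n-\min(f,n)$ shows that the lower limit is at least $I(\min(f,n))$, and we let $n\to\infty$.
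\end{proof}

To deduce Theorem \ref{Th3}, take a continuous $(1,1)$-form $\theta$ on $M$ and write $\theta=f\omega_P$ on $\Hyp$. Then $\int|f|\,d\mu\leq C\|T\|$, and Proposition \ref{prop:ergodic} together with Theorem \ref{Th2} gives, for almost every $x$,
\[
\frac1{m(r)}\int_\D\log^+\frac r{|\zeta|}\ \phi_x^*\theta\ \longrightarrow\ \frac{2\pi}{\mass(T)}\int T\wedge\theta=\frac{\int T\wedge\theta}{T\cdot K-\nu(T,\varphi)} .
\]
We apply this to $\omega$, which bounds the masses of these positive currents, and to a countable dense set of forms. Since $m(r)\sim\log\frac1{1-r}$, the theorem follows.

\subsection{Example A: Compact invariant curves}

Let $Y\not\subset E$ be an irreducible compact curve tangent to $\F$, with normalization $\tilde Y$ of genus $g$. The section $v$ induces a section of $T\tilde Y\otimes K$, with zeros of orders $m_1,\dots,m_n\geq1$ at the points over $E$. Suppose that $2g-2+n>0$, so that the leaf $Y\setminus E$ is hyperbolic. For the integration current $T=[Y]$ we have
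\[
\mass(T)=2\pi(2g-2+n),\qquad T\cdot K=2g-2+\sum m_i .
\]
The escape time of $\zeta^m\p_\zeta$ is comparable to $|\zeta|^{1-m}$ for $m\geq2$, and to $|\log|\zeta||$ for $m=1$. Hence $\nu(T,\varphi)=\sum(m_i-1)$, in agreement with Theorem \ref{Th2}. If some $m_i\geq2$, then $\int e^{2\varphi}\,T\wedge\omega_0$ diverges, so Proposition \ref{prop:escape} fails for $\epsilon=0$.

\subsection{Example B: Foliations of projective space}\label{sect:ExB}

A foliation of degree $d\geq2$ on $\C P^k$ has $K=\mathcal O(d-1)$. Let $\omega$ be the Fubini--Study form in the class of a hyperplane. Whatever the singular set is, Theorem \ref{Th1} gives
\[
\mass(T)\leq2\pi(d-1)\|T\| .
\]
Equality holds for an invariant line containing $d+1$ distinct singular points, such as the line at infinity of a generic polynomial vector field of degree $d$ on $\C^2$. By Corollary \ref{Cor1} it also holds for every $T$ carried by hyperbolic leaves when $E$ is nondegenerate. If in the latter case $T$ is extremal, then by Theorem \ref{Th3} almost every leaf has the Nevanlinna characteristic
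\[
\int_\D\log^+\frac r{|\zeta|}\ \phi_x^*\omega\ \sim\ \frac1{d-1}\,\log\frac1{1-r}.
\]

\subsection{Example C: Leaves with cusps along singular curves}

Let $B$ be a compact Riemann surface of genus $g\geq2$, and let $S\to B$ be a flat $\C P^1$-bundle. Take a meromorphic 1-form $\tau$ on $B$ with polar divisor $D=\sum_{i=1}^nm_ip_i$, $n\geq1$. On $M=S\times\C P^1$, with projection $\pi\colon M\to B$ and affine coordinate $y$ on the second factor, the flat connection and the equation $dy=y\tau$ define a saturated foliation with $K=\pi^*(K_B+D)$. Near $p_i$ it is generated by
\[
x^{m_i}\p_x+b_i(x)\,y\p_y,\qquad b_i(0)\neq0,
\]
and $E$ consists of $2n$ rational curves.

Let $T$ be a nonzero harmonic current of the flat foliation on $S\times\{0\}$, which exists by \cite{Ga}. The current $\pi_*T$ is a harmonic function on $B$, hence a constant, and we normalize it to be $1$. The leaves in $S\times\{0\}$ are unramified coverings of $B\setminus\{p_1,\dots,p_n\}$, and those of infinite degree have infinitely many cusps on $E$. Their Poincar\'e metric is pulled back from the base, so
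\[
\mass(T)=2\pi(2g-2+n),\qquad T\cdot K=2g-2+\sum m_i .
\]
On these leaves the escape time is comparable to that of $x^{m_i}\p_x$. Thus $\nu(T,\varphi)=\sum(m_i-1)$, which again confirms Theorem \ref{Th2}. If the monodromy of $S$ has no finite orbit, then no leaf in $S\times\{0\}$ is contained in a compact curve. So the correction term is also needed for currents carried by transcendental leaves.

\section{Outlook}

We have shown that every harmonic current defines a finite measure $T\wedge\omega_P$ that is invariant under the leafwise heat diffusion. Ergodic methods that require only such a measure are therefore available for all foliations by curves on compact complex manifolds. The theory of Lyapunov exponents requires in addition the integrability of the holonomy cocycle, which we have not addressed.

The number $T\cdot K-\nu(T,\varphi)$ also makes sense for currents carried by non-hyperbolic leaves. For a compact invariant curve it is still minus the Euler characteristic of the leaf, by the computation of Example A. We have not determined it for general currents of this kind.

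Finally, Proposition \ref{prop:bounds} determines $\nu(T,\varphi)$ only for special singularities. In dimension two it would be natural to express this number through the reduction of singularities.

\end{document}
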